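\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{definition}[theo]{Definition}
\newtheorem{que}[theo]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\z}{\vec{z}}
\newcommand{\e}{\vec{e}}
\newcommand{\supp}{\operatorname{supp}}

\title{Approximating $k$-Clique within $k^{1-\epsilon}$ is W[1]-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Write $\omega(G)$ for the clique number of a graph $G$. For every fixed $0<\epsilon<1$, we give a deterministic algorithm that turns a graph $G$ and an integer $k$ into a graph $G'$ and an integer $K$ in time $f(k)\cdot|G|^{O(1/\epsilon)}$, where (1) $K\le 2^{O(2^k/\epsilon)}$, (2) $\omega(G')=K$ when $\omega(G)\ge k$, and (3) $\omega(G')<K^{\epsilon}$ when $\omega(G)<k$. Hence, unless $FPT=W[1]$, no FPT-algorithm approximates $k$-Clique within a factor of $k^{1-\epsilon}$. The best ratio previously excluded under this assumption was $k^{o(1)}$.
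\end{abstract}

\section{Introduction}

The $k$-Clique problem asks whether a graph $G$ has $k$ pairwise adjacent vertices. It is $W[1]$-complete with parameter $k$~\cite{DF95}. It is therefore not expected to have an FPT-algorithm, that is, one running in time $f(k)\cdot|G|^{O(1)}$ for a computable function $f$. A single vertex is a $k$-approximate solution, and no FPT-algorithm with ratio $o(k)$ is known.

Lin~\cite{Lin21} proved that every constant ratio is $W[1]$-hard to achieve. Karthik and Khot~\cite{KK22} raised the ratio to $k^{1/h(k)}$ for any unbounded nondecreasing computable function $h$. Chen, Feng, Laekhanukit and Liu~\cite{CFLL23} then found a simpler proof of the same bound. In these results the exponent tends to zero, so they leave room even for a $k^{0.001}$-approximation. This leads to the following question.

\begin{que}\label{que:poly}
Is there a constant $\delta>0$ for which it is $W[1]$-hard to tell graphs with $\omega(G)\ge k$ from graphs with $\omega(G)<k^{1-\delta}$?
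\end{que}

We show that the answer is yes, and that every constant $\delta<1$ works.

\begin{theo}\label{thm:main}
There are a computable function $f$ and a deterministic algorithm with the following behavior. Given a graph $G$ and positive integers $k$ and $t$, the algorithm runs in time $f(k,t)\cdot|G|^{O(t)}$ and returns a graph $G'$ and the integer $K=2^{t\cdot 2^{\max\{k,8\}}}$, where
\begin{itemize}
\item $\omega(G)\ge k$ implies $\omega(G')=K$,
\item $\omega(G)<k$ implies $\omega(G')<K^{1/t}$.
\end{itemize}
\end{theo}

\begin{cor}\label{cor:main}
Suppose that $W[1]\ne FPT$. Fix $0<\epsilon<1$ and a computable function $g$.
\begin{itemize}
\item No algorithm distinguishes $\omega(G)\ge k$ from $\omega(G)<k^{\epsilon}$ in time $g(k)\cdot|G|^{O(1)}$.
\item No algorithm finds a clique of size at least $\omega(G)^{\epsilon}$ in time $g(\omega(G))\cdot|G|^{O(1)}$.
\end{itemize}
Both statements also hold for independent sets.
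\end{cor}

The exponent $1-\epsilon$ in the ratio cannot be replaced by $1$, because ratio $k$ is trivial. The new ingredient is an encoding of $k$ vertices by short labels, in which even a polynomially small fraction of the labels contains a local certificate for the whole clique.

\subsection{Overview of the reduction}

Let $G$ have $n$ vertices, split into color classes $V_1,\ldots,V_k$. We look for a clique $v_1\in V_1,\ldots,v_k\in V_k$. It helps to start with the reduction of~\cite{CFLL23}, which builds on the Hadamard encoding of~\cite{Lin21}. Each vertex $v$ gets a name $\sigma(v)$, which is a vector over $\F_q$. Each index $\vec{r}\in\F_q^k$ is meant to carry the label $\sum_i\vec{r}[i]\,\sigma(v_i)$. The new graph has a vertex for each index and each conceivable label.

If two indices differ only in coordinate $i$, the difference of their labels reveals $v_i$. If they differ only in coordinates $i$ and $j$, it reveals the pair $v_i,v_j$, and one can check that this pair is an edge. A solution gives a clique of size $K=q^k$. However, the labels on the hyperplane $\vec{r}[1]=0$ ignore $v_1$, so a clique on the other $k-1$ colors already gives a clique of size $K^{1-1/k}$. The exponent $1/k$ appears because each color owns just one of the $k$ coordinates of an index.

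We let all the colors share the coordinates. Put $Q=\F_2^k$ and $m=2^k$, and cut the name of $v$ into $m$ short pieces $\sigma(v,\z)$, one for each $\z\in Q$. An index is now a function $a:Q\to\F_2$, so there are $N=2^m$ indices. The intended label of $a$ also has $m$ pieces:
\begin{equation}\label{eq:label}
y_a(\z)=\sum_{i\in[k]}a(\z+\e_i)\,\sigma(v_i,\z)\qquad(\z\in Q).
\end{equation}
Each piece is a Hadamard symbol whose coefficients are the values of $a$ at the $k$ neighbors of $\z$ in the cube. A whole label is only as long as one name. It has $O(\log n)$ bits, plus a number of bits depending only on $k$, so we can afford to list all labels.

Let $Q_i$ be the half cube $\{\z:\z[i]=1\}$. A point $\z$ outside $Q_i$ has exactly one neighbor in $Q_i$, namely $\z+\e_i$. Suppose that $a$ and $b$ agree outside $Q_i$, and put $d=a+b$. Then the other colors cancel on the opposite half of the cube:
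\[
y_a(\z)+y_b(\z)=d(\z+\e_i)\,\sigma(v_i,\z)\qquad(\z\notin Q_i).
\]
The differences $d$ that isolate $v_i$ in this way form a subspace whose dimension is \emph{half} that of the index space, for every $i$. Hence any set of more than $\sqrt N$ indices contains such a pair. This is the source of the polynomial gap.

Two difficulties remain.
\begin{itemize}
\item[(P1)] A pair of labels shows only the pieces of $v_i$ at which $d(\z+\e_i)=1$. There may be too few of these to identify $v_i$.
\item[(P2)] Different pairs of labels in a clique may point to different vertices of $V_i$.
\end{itemize}
For (P1), we take names from an error-correcting code and show that few differences have small support. It follows that any set of more than $N^{7/8}$ indices contains a \emph{star}: a center $a$ and indices $a_1,\ldots,a_k$ such that $a+a_i$ shows a constant fraction of the pieces of $v_i$. For (P2), we follow~\cite{CFLL23} and compare the three sides of the triangle $a,a_i,a_j$. We choose the code so that sums of two or four distinct names are nonzero almost everywhere. This forces the three sides to point to the same vertices.

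The result is a gap of $N$ versus $N^{7/8}$. A sparse graph product with a constant number of factors enlarges it to $K$ versus $K^{\epsilon}$.

\subsection{Related work}

In the classical setting, the connection between cliques and proof systems~\cite{FGLSS96} led to the NP-hardness of approximating the clique number within $n^{1-\epsilon}$~\cite{Has99,Zuc07}. The cliques in those instances grow with the graph, so these results do not exclude FPT-approximations. See~\cite{FKLM20} for a survey of the parameterized setting.

Under $W[1]\ne FPT$, the strongest earlier bounds we know of are the $k^{o(1)}$ bounds of~\cite{KK22,CFLL23}. The paper closest to ours is~\cite{CFLL23}, which creates a gap of $q^k$ versus $q^{k-1}$. We take from it the use of Sidon sets and the idea of decoding a clique from one center and $k$ neighbors. What we add is the encoding~\eqref{eq:label}, and the analysis showing that it gives a gap with a constant exponent. Our output parameter is doubly exponential in $k$, whereas the constant-gap reductions of~\cite{Lin21,CFLL23} have singly exponential parameters. This has no effect on $W[1]$-hardness.

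Larger ratios were known under stronger hypotheses. Every ratio $o(k)$ is excluded under Gap-ETH~\cite{CCK17}, and also under the Strongish Planted Clique Hypothesis, an average-case assumption~\cite{MRS21}. Under ETH, a ratio $k^{o(1)}$ was excluded in~\cite{LRSW22} and a ratio of the form $k^{1-o(1)}$ in~\cite{LRSW23}. ETH was also shown to imply the Parameterized Inapproximability Hypothesis (PIH) of~\cite{LRSZ20}, with nearly optimal time bounds~\cite{GLRSW24,GLRSW25,BKM25}. However, algorithms announced in October 2026 refute ETH, and with it Gap-ETH; see~\cite{OpenAI26} and the account in~\cite{MIT26}. This gives further reason to base hardness on $W[1]\ne FPT$ alone. Our proof uses neither these hypotheses nor their refutation.

The idea of cutting each item into exponentially many pieces, and adding pieces so that the unwanted ones cancel, is known in information theory. It underlies the coded caching scheme of Maddah-Ali and Niesen~\cite{MN14}, and related ideas appear in private information retrieval~\cite{SJ17} and amortized secret sharing~\cite{AA18}. The property of the cube that we use is that the edges leaving $Q_i$ form a perfect matching between the two halves. This is a simple case of the large induced matchings studied in Ruzsa--Szemer\'edi graphs~\cite{FHS15}, whose link with caching is described in~\cite{STD17}. Our last step is the standard randomized graph product of Berman and Schnitger~\cite{BS92}, in its disperser form~\cite{Zuc96,Zuc07}.

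\section{Preliminaries}

Graphs are finite and simple, and input graphs have at least one vertex. Logarithms have base $2$, and $[k]=\{1,\ldots,k\}$. All fields in the proofs have characteristic $2$, so subtraction is the same as addition. We write $\z[i]$ for the $i$th coordinate of $\z\in\F_2^k$, and $\e_i$ for the $i$th unit vector. The support of a function $d$ with values in $\F_2$ is $\supp(d)=\{\z:d(\z)=1\}$. We use the standard estimate
\begin{equation}\label{eq:binom}
\sum_{j=0}^{p}\binom{M}{j}\le\Big(\frac{eM}{p}\Big)^{p}\qquad\text{for integers }1\le p\le M.
\end{equation}

The hypothesis $W[1]\ne FPT$ is equivalent to the statement that $k$-Clique has no FPT-algorithm~\cite{DF95}. We start from the colored form of the problem.

\begin{definition}[$k$-Multi-Color-Clique]
An instance is a graph whose vertex set is partitioned into independent sets $V_1,\ldots,V_k$. A solution is a tuple $(v_1,\ldots,v_k)\in V_1\times\cdots\times V_k$ of pairwise adjacent vertices.
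\end{definition}

The next statement is well known; see, for example,~\cite{FHRV09}. The Appendix gives a proof.

\begin{theo}\label{thm:mcc}
Given a graph $G$ and a positive integer $k$, put $k_0=\max\{k,8\}$. In time polynomial in $|G|$ and $k$, one can construct an instance of $k_0$-Multi-Color-Clique with at most $k_0(|V(G)|+7)$ vertices that has a solution exactly when $\omega(G)\ge k$.
\end{theo}

\section{Gap-reduction from $k$-Multi-Color-Clique to $k$-Clique}

Fix an instance of $k$-Multi-Color-Clique with $k\ge8$. Let $V=V_1\cup\cdots\cup V_k$ be its vertex set, $E$ its edge set, and $n=|V|\ge1$. Put
\[
Q=\F_2^k,\qquad m=|Q|=2^k,\qquad \Lambda=\{a: Q\to\F_2\},\qquad N=|\Lambda|=2^m.
\]
The elements of $\Lambda$ are called \emph{indices}. They form a vector space over $\F_2$. For $i\in[k]$, let
\[
Q_i=\{\z\in Q:\z[i]=1\},\qquad T_i=\{d\in\Lambda:\supp(d)\subseteq Q_i\}.
\]
Thus $T_i$ is a subspace of dimension $m/2$. For $h\ne i$, adding $\e_h$ does not change the $i$th coordinate of a point. Therefore
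\begin{equation}\label{eq:cube}
d(\z+\e_h)=0\qquad\text{whenever } d\in T_i,\ \z\notin Q_i\text{ and }h\ne i.
\end{equation}

We first give names to the vertices. We use the Sidon set that underlies the double-error-correcting BCH code~\cite{BR60}, followed by a Reed--Solomon code.

\begin{lemma}\label{lem:code}
In time $2^{O(km)}\cdot n^{O(1)}$ one can compute a positive integer $\ell$ and a map $\sigma:V\times Q\to\F_2^{\ell}$ with the following properties.
\begin{itemize}
\item[(i)] $\ell m\le(k+1)m+256\log n$.
\item[(ii)] For every $U\subseteq V$ with $|U|\in\{2,4\}$, fewer than $m/128$ points $\z\in Q$ satisfy $\sum_{v\in U}\sigma(v,\z)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $r=m/128$, which is an even integer because $k\ge8$. Set
\[
\ell=k+\lceil 2(\log n)/r\rceil,\qquad s=\ell r/2.
\]
Then (i) holds, $s$ is an integer, $2^s\ge n$ and $2^{\ell}\ge m$. Choose distinct elements $\alpha_v\in\F_{2^s}$ for $v\in V$, and distinct elements $\beta_{\z}\in\F_{2^\ell}$ for $\z\in Q$.

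The space $\F_{2^s}\times\F_{2^s}$ has dimension $2s=\ell r$ over $\F_2$. So does the space of polynomials over $\F_{2^\ell}$ of degree less than $r$. Fix an $\F_2$-linear bijection $\phi$ from the first space to the second. Identify $\F_{2^\ell}$ with $\F_2^\ell$ as a vector space, and define
\[
P_v=\phi(\alpha_v,\alpha_v^3),\qquad \sigma(v,\z)=P_v(\beta_{\z}).
\]

We claim that $\sum_{v\in U}(\alpha_v,\alpha_v^3)\ne(0,0)$ when $|U|\in\{2,4\}$. For $|U|=2$, the first coordinate is nonzero. For $|U|=4$, suppose that four distinct elements $x_1,\ldots,x_4$ satisfy $x_1+x_2=x_3+x_4$ and $x_1^3+x_2^3=x_3^3+x_4^3$. Put $c=x_1+x_2\ne0$. In characteristic $2$,
\[
x_1^3+x_2^3=c^3+c\,x_1x_2\quad\text{and}\quad x_3^3+x_4^3=c^3+c\,x_3x_4.
\]
Hence $x_1x_2=x_3x_4$, and so $(X+x_1)(X+x_2)=(X+x_3)(X+x_4)$. This is impossible for distinct elements, which proves the claim.

By the claim, $\sum_{v\in U}P_v$ is a nonzero polynomial of degree less than $r$. It has fewer than $r=m/128$ roots, which gives (ii).

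The two fields can be built by exhaustive search for irreducible polynomials. Since $s\le\ell m$ and $n\le2^s$, the whole computation takes time $2^{O(\ell m)}$. By (i), this is $2^{O(km)}\cdot n^{O(1)}$.
\end{proof}

Next we describe the configuration of indices from which a solution will be decoded.

\begin{definition}[Star]
An index $d$ is \emph{$i$-good} if $d\in T_i$ and
\[
|\supp(d)\setminus Q_j|\ge m/64\qquad\text{for every }j\in[k]\setminus\{i\}.
\]
A \emph{star} in a set $S\subseteq\Lambda$ is a tuple $(a,a_1,\ldots,a_k)$ of elements of $S$ such that $a+a_i$ is $i$-good for every $i\in[k]$.
\end{definition}

The $k+1$ members of a star are distinct. Indeed, a good index is nonzero, so $a_i\ne a$. For $i\ne j$, the support of $a+a_i$ has a point outside $Q_j$ and the support of $a+a_j$ does not, so $a_i\ne a_j$.

\begin{lemma}\label{lem:star}
Every set $S\subseteq\Lambda$ with $|S|>N^{7/8}$ contains a star.
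\end{lemma}

\begin{proof}
Let $B_i$ be the set of elements of $T_i$ that are not $i$-good. Note that $0\in B_i$. For each $d\in B_i$ there is some $j\ne i$ such that $d$ has fewer than $m/64$ ones on $Q_i\setminus Q_j$. The sets $Q_i\setminus Q_j$ and $Q_i\cap Q_j$ have $m/4$ points each, and $d$ is determined by its values on them. By~\eqref{eq:binom} and $16e<2^6$,
\[
|B_i|\le k\cdot2^{m/4}\cdot(16e)^{m/64}\le k\cdot 2^{m/4+3m/32}=k\cdot2^{11m/32}.
\]

Let $S_i$ be the set of those $a\in S$ for which there is no $b\in S$ with $a+b$ being $i$-good. Consider a coset $C$ of $T_i$ that contains some $a\in S_i$. Every $b\in S\cap C$ satisfies $a+b\in B_i$, so $|S_i\cap C|\le|B_i|$. The subspace $T_i$ has $2^{m/2}$ cosets, and therefore $|S_i|\le k\cdot2^{27m/32}$.

We have $k^2\le2^{m/32}$ for all $k\ge8$. For $k=8$ this reads $64\le256$, and increasing $k$ by one less than doubles the left side while it squares the right side. Hence
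\[
|S_1\cup\cdots\cup S_k|\le k^2\cdot2^{27m/32}\le2^{7m/8}=N^{7/8}<|S|.
\]
Choose $a\in S$ outside this union. For each $i$ there is $a_i\in S$ such that $a+a_i$ is $i$-good, and these indices form a star.
\end{proof}

\noindent\textit{Construction of the graph $H$.} A \emph{label} is a function $y:Q\to\F_2^\ell$. The vertices of $H$ are all pairs $(a,y)$, where $a$ is an index and $y$ is a label. The vertices with index $a$ form the \emph{cloud} $C_a$.

For $d\in\Lambda$ and distinct $i,j\in[k]$, let
\[
Z_{ij}(d)=\{\z\in Q: d(\z+\e_h)=0\text{ for all }h\in[k]\setminus\{i,j\}\}.
\]
Consider two vertices $(a,y)$ and $(b,y')$, and put $d=a+b$. They \emph{pass the $\{i,j\}$-test} if there is an edge $\{v,w\}\in E$ with $v\in V_i$ and $w\in V_j$ such that
\begin{equation}\label{eq:test}
y(\z)+y'(\z)=d(\z+\e_i)\,\sigma(v,\z)+d(\z+\e_j)\,\sigma(w,\z)\qquad\text{for all }\z\in Z_{ij}(d).
\end{equation}
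This condition is symmetric in the two vertices. They are adjacent in $H$ if $a\ne b$ and they pass the $\{i,j\}$-test for all distinct $i,j\in[k]$. In particular, each cloud is an independent set.

By Lemma~\ref{lem:code}(i),
\begin{equation}\label{eq:size}
|V(H)|=2^m\cdot2^{\ell m}\le2^{(k+2)m}\cdot n^{256}.
\end{equation}
Each test can be decided by trying every edge of $E$. So $H$ can be built in time $2^{O(km)}\cdot n^{O(1)}$.

\begin{lemma}\label{lem:comp}
If the instance has a solution, then $H$ has a clique with one vertex in each of its $N$ clouds.
\end{lemma}

\begin{proof}
Let $(v_1,\ldots,v_k)$ be a solution, and define $y_a$ by~\eqref{eq:label} for each $a\in\Lambda$. For distinct $a,b$ and $d=a+b$,
\[
y_a(\z)+y_b(\z)=\sum_{h\in[k]}d(\z+\e_h)\,\sigma(v_h,\z).
\]
When $\z\in Z_{ij}(d)$, the terms with $h\notin\{i,j\}$ vanish. Thus~\eqref{eq:test} holds with the edge $\{v_i,v_j\}$, and the vertices $(a,y_a)$ are pairwise adjacent.
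\end{proof}

\begin{lemma}\label{lem:sound}
If the instance has no solution, then $\omega(H)\le N^{7/8}$.
\end{lemma}

\begin{proof}
Let $X$ be a clique of $H$ with $|X|>N^{7/8}$. We will find a solution. The vertices of $X$ have distinct indices, so we may write $X=\{(b,y_b):b\in S\}$ with $|S|=|X|$. Here the labels $y_b$ are arbitrary and need not have the form~\eqref{eq:label}. By Lemma~\ref{lem:star}, $S$ contains a star $(a,a_1,\ldots,a_k)$. Put $d_i=a+a_i$.

\medskip
\noindent\textit{Claim 1.} For each $i\in[k]$ there is a vertex $v_i\in V_i$ with
\begin{equation}\label{eq:vertex}
y_a(\z)+y_{a_i}(\z)=d_i(\z+\e_i)\,\sigma(v_i,\z)\qquad\text{for all }\z\notin Q_i.
\end{equation}

\noindent\textit{Proof of Claim 1.} Take any $j\ne i$. The vertices $(a,y_a)$ and $(a_i,y_{a_i})$ are distinct members of $X$, so they pass the $\{i,j\}$-test with some edge. Let $v_i$ be the endpoint of that edge in $V_i$. For $\z\notin Q_i$, equation~\eqref{eq:cube} gives both $\z\in Z_{ij}(d_i)$ and $d_i(\z+\e_j)=0$. So~\eqref{eq:test} reduces to~\eqref{eq:vertex}.

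\medskip
Fix vertices $v_1,\ldots,v_k$ as in Claim 1.

\medskip
\noindent\textit{Claim 2.} $\{v_i,v_j\}\in E$ for all distinct $i,j\in[k]$.

\medskip
\noindent\textit{Proof of Claim 2.} Let $d=a_i+a_j=d_i+d_j$ and $W=Q\setminus(Q_i\cup Q_j)$. For $\z\in W$, apply~\eqref{eq:cube} to $d_i$ and to $d_j$. This gives
\[
\z\in Z_{ij}(d),\qquad d(\z+\e_i)=d_i(\z+\e_i),\qquad d(\z+\e_j)=d_j(\z+\e_j).
\]
The vertices $(a_i,y_{a_i})$ and $(a_j,y_{a_j})$ are distinct members of $X$, so they pass the $\{i,j\}$-test. Hence there is an edge $\{w_i,w_j\}\in E$, with $w_i\in V_i$ and $w_j\in V_j$, such that
\[
y_{a_i}(\z)+y_{a_j}(\z)=d_i(\z+\e_i)\,\sigma(w_i,\z)+d_j(\z+\e_j)\,\sigma(w_j,\z)\qquad\text{for all }\z\in W.
\]
Add to this the equations~\eqref{eq:vertex} for $i$ and for $j$. The labels cancel, and for all $\z\in W$ we obtain
\begin{equation}\label{eq:triangle}
d_i(\z+\e_i)\big(\sigma(v_i,\z)+\sigma(w_i,\z)\big)+d_j(\z+\e_j)\big(\sigma(v_j,\z)+\sigma(w_j,\z)\big)=0.
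\end{equation}

Suppose that $v_i\ne w_i$, and let $R=\{\z\in W:d_i(\z+\e_i)=1\}$. The map $\z\mapsto\z+\e_i$ is a bijection from $W$ to $Q_i\setminus Q_j$. Since $d_i$ is $i$-good, it follows that $|R|\ge m/64$. By~\eqref{eq:triangle}, each $\z\in R$ falls into one of two cases.
\begin{itemize}
\item $v_j=w_j$ or $d_j(\z+\e_j)=0$. Then $\sigma(v_i,\z)+\sigma(w_i,\z)=0$.
\item $v_j\ne w_j$ and $d_j(\z+\e_j)=1$. Then $\sigma(v_i,\z)+\sigma(w_i,\z)+\sigma(v_j,\z)+\sigma(w_j,\z)=0$. The four vertices are distinct, because $V_i$ and $V_j$ are disjoint.
\end{itemize}
By Lemma~\ref{lem:code}(ii), each case covers fewer than $m/128$ points. Thus $|R|<m/64$, a contradiction. So $v_i=w_i$. Exchanging the roles of $i$ and $j$ gives $v_j=w_j$. Therefore $\{v_i,v_j\}=\{w_i,w_j\}\in E$.

\medskip
By Claim 2, $(v_1,\ldots,v_k)$ is a solution.
\end{proof}

Lemmas~\ref{lem:comp} and~\ref{lem:sound} already answer Question~\ref{que:poly} for every $\delta<1/8$.

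\subsection{Amplifying the gap}

Fix a positive integer $t$ and let $K=N^t$. We take a product of $8t$ copies of $H$, but keep only $K$ tuples of clouds, as in~\cite{BS92,Zuc96}. The choice of tuples does not depend on $n$, so it can be made deterministically.

\begin{lemma}\label{lem:disp}
There is a sequence $\tau_1,\ldots,\tau_K\in\Lambda^{8t}$ such that, for every $S\subseteq\Lambda$ with $|S|\le N^{7/8}$,
\[
|\{p\in[K]:\tau_p\in S^{8t}\}|<N.
\]
Such a sequence can be found in time bounded by a computable function of $k$ and $t$.
\end{lemma}

\begin{proof}
Draw the $\tau_p$ independently and uniformly from $\Lambda^{8t}$. Fix $S$ with $|S|\le N^{7/8}$. Each $\tau_p$ lies in $S^{8t}$ with probability at most $(N^{-1/8})^{8t}=1/K$. The probability that this happens for at least $N$ values of $p$ is at most
\[
\binom{K}{N}K^{-N}\le\frac1{N!}<2^{-N},
\]
where we used $N\ge4$. There are at most $2^N$ sets $S$, so some sequence works for all of them. To find one, check each of the $N^{8tK}$ sequences against each set $S$.
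\end{proof}

\noindent\textit{Construction of the graph $G'$.} A vertex of $G'$ is a tuple $(p,x_1,\ldots,x_{8t})$ such that
\begin{itemize}
\item $p\in[K]$, and $x_h$ belongs to the cloud $C_{\tau_p[h]}$ for each $h\in[8t]$,
\item the set $\{x_1,\ldots,x_{8t}\}$ is a clique of $H$.
\end{itemize}
We call $x_1,\ldots,x_{8t}$ the \emph{entries} of this vertex. They need not be distinct. Two vertices of $G'$ are adjacent if their values of $p$ differ and their entries together form a clique of $H$.

\begin{lemma}\label{lem:amp}
If the instance has a solution, then $\omega(G')=K$. Otherwise $\omega(G')<N=K^{1/t}$.
\end{lemma}

\begin{proof}
The vertices of a clique of $G'$ have distinct values of $p$, so $\omega(G')\le K$ in all cases.

Suppose there is a solution. Lemma~\ref{lem:comp} gives a clique $\{u_a:a\in\Lambda\}$ of $H$ with $u_a\in C_a$. The $K$ vertices $(p,u_{\tau_p[1]},\ldots,u_{\tau_p[8t]})$, for $p\in[K]$, then form a clique of $G'$.

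Suppose there is no solution, and let $X'$ be a clique of $G'$. Let $X$ be the set of all entries of vertices of $X'$. By the definition of the vertices and edges of $G'$, the set $X$ is a clique of $H$. By Lemma~\ref{lem:sound}, the set $S$ of indices occurring in $X$ has at most $N^{7/8}$ elements. Each vertex $(p,x_1,\ldots,x_{8t})$ of $X'$ satisfies $\tau_p\in S^{8t}$, and the values of $p$ are distinct. Lemma~\ref{lem:disp} now gives $|X'|<N$.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given $(G,k,t)$, use Theorem~\ref{thm:mcc} to obtain an equivalent instance of $k_0$-Multi-Color-Clique, where $k_0=\max\{k,8\}$. It has $n\le k_0(|V(G)|+7)$ vertices. Build $H$ and $G'$ from this instance, with $k_0$ in place of $k$. Then $K=N^t=2^{t\cdot2^{k_0}}$, and Lemma~\ref{lem:amp} gives the two required implications.

By~\eqref{eq:size},
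\[
|V(G')|\le K\cdot|V(H)|^{8t}\le 2^{O(tk_02^{k_0})}\cdot n^{2048t}.
\]
Once $H$ and the sequence of Lemma~\ref{lem:disp} are known, $G'$ can be written down in time polynomial in this bound. The total time is therefore $f(k,t)\cdot|G|^{O(t)}$ for a computable function $f$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} to an instance $(G,k)$ of $k$-Clique, with the constant $t=\lceil1/\epsilon\rceil$. This takes FPT time, $K$ is a computable function of $k$, and $K^{1/t}\le K^\epsilon$.

An algorithm of the first kind, run on $(G',K)$, decides whether $\omega(G)\ge k$. An algorithm of the second kind, run on $G'$, stops within $\max_{j\le K}g(j)\cdot|G'|^{O(1)}$ steps, because $\omega(G')\le K$. Its output has at least $K^\epsilon$ vertices exactly when $\omega(G)\ge k$. In either case $k$-Clique has an FPT-algorithm, so $W[1]=FPT$. For independent sets, replace $G'$ by its complement.
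\end{proof}

\section{Conclusion}

We have shown that approximating $k$-Clique within $k^{1-\epsilon}$ is $W[1]$-hard for every constant $\epsilon>0$. The reduction is deterministic and needs no linearity test or PCP theorem. Its exponent of $|G|$ grows linearly in $1/\epsilon$, so it does not allow $\epsilon$ to tend to zero with $k$. In particular, it does not show that $W[1]\ne FPT$ excludes every ratio $o(k)$, nor that it implies PIH. Both problems remain open. It would also be interesting to obtain a polynomial gap with an output parameter that is only singly exponential in $k$.

\begin{thebibliography}{99}

\bibitem{AA18} B.~Applebaum and B.~Arkis. On the power of amortization in secret sharing: $d$-uniform secret sharing and CDS with constant information rate. In \emph{TCC}, 2018.

\bibitem{BKM25} M.~Bafna, Karthik C.~S., and D.~Minzer. Near optimal constant inapproximability under ETH for fundamental problems in parameterized complexity. In \emph{STOC}, 2025.

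\bibitem{BS92} P.~Berman and G.~Schnitger. On the complexity of approximating the independent set problem. \emph{Information and Computation}, 96, 1992.

\bibitem{BR60} R.~C. Bose and D.~K. Ray-Chaudhuri. On a class of error correcting binary group codes. \emph{Information and Control}, 3, 1960.

\bibitem{CCK17} P.~Chalermsook, M.~Cygan, G.~Kortsarz, B.~Laekhanukit, P.~Manurangsi, D.~Nanongkai, and L.~Trevisan. From Gap-ETH to FPT-inapproximability: Clique, dominating set, and more. In \emph{FOCS}, 2017.

\bibitem{CFLL23} Y.~Chen, Y.~Feng, B.~Laekhanukit, and Y.~Liu. Simple combinatorial construction of the $k^{o(1)}$-lower bound for approximating the parameterized $k$-clique. arXiv:2304.07516, 2023.

\bibitem{DF95} R.~G. Downey and M.~R. Fellows. Fixed-parameter tractability and completeness II: On completeness for W[1]. \emph{Theoretical Computer Science}, 141, 1995.

\bibitem{FGLSS96} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra, and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{Journal of the ACM}, 43, 1996.

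\bibitem{FKLM20} A.~E. Feldmann, Karthik C.~S., E.~Lee, and P.~Manurangsi. A survey on approximation in parameterized complexity: Hardness and algorithms. \emph{Algorithms}, 13, 2020.

\bibitem{FHRV09} M.~R. Fellows, D.~Hermelin, F.~Rosamond, and S.~Vialette. On the parameterized complexity of multiple-interval graph problems. \emph{Theoretical Computer Science}, 410, 2009.

\bibitem{FHS15} J.~Fox, H.~Huang, and B.~Sudakov. On graphs decomposable into induced matchings of linear sizes. arXiv:1512.07852, 2015.

\bibitem{GLRSW24} V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, and K.~Wu. Parameterized inapproximability hypothesis under exponential time hypothesis. In \emph{STOC}, 2024.

\bibitem{GLRSW25} V.~Guruswami, B.~Lin, X.~Ren, Y.~Sun, and K.~Wu. Almost optimal time lower bound for approximating parameterized clique, CSP, and more, under ETH. arXiv:2404.08870, 2024.

\bibitem{Has99} J.~H{\aa}stad. Clique is hard to approximate within $n^{1-\epsilon}$. \emph{Acta Mathematica}, 182, 1999.

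\bibitem{KK22} Karthik C.~S. and S.~Khot. Almost polynomial factor inapproximability for parameterized $k$-clique. In \emph{CCC}, 2022. arXiv:2112.03983.

\bibitem{Lin21} B.~Lin. Constant approximating $k$-clique is W[1]-hard. In \emph{STOC}, 2021. arXiv:2102.04769.

\bibitem{LRSW22} B.~Lin, X.~Ren, Y.~Sun, and X.~Wang. On lower bounds of approximating parameterized $k$-clique. In \emph{ICALP}, 2022. arXiv:2111.14033.

\bibitem{LRSW23} B.~Lin, X.~Ren, Y.~Sun, and X.~Wang. Improved hardness of approximating $k$-clique under ETH. In \emph{FOCS}, 2023. arXiv:2304.02943.

\bibitem{LRSZ20} D.~Lokshtanov, M.~S. Ramanujan, S.~Saurabh, and M.~Zehavi. Parameterized complexity and approximability of directed odd cycle transversal. In \emph{SODA}, 2020.

\bibitem{MN14} M.~A. Maddah-Ali and U.~Niesen. Fundamental limits of caching. \emph{IEEE Transactions on Information Theory}, 60, 2014.

\bibitem{MRS21} P.~Manurangsi, A.~Rubinstein, and T.~Schramm. The strongish planted clique hypothesis and its consequences. In \emph{ITCS}, 2021.

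\bibitem{MIT26} MIT Hardness Group, J.~Brunner, E.~D. Demaine, F.~Frei, T.~Gomez, M.~Hecher, J.~Li, and J.~Lynch. ETH is dead, long live SH. arXiv:2611.02650, 2026.

\bibitem{OpenAI26} OpenAI. The exponential time hypothesis is false. Preprint, github.com/openai/math, October 2026.

\bibitem{STD17} K.~Shanmugam, A.~M. Tulino, and A.~G. Dimakis. Coded caching with linear subpacketization is possible using Ruzsa--Szemer\'edi graphs. arXiv:1701.07115, 2017.

\bibitem{SJ17} H.~Sun and S.~A. Jafar. The capacity of private information retrieval. \emph{IEEE Transactions on Information Theory}, 63, 2017.

\bibitem{Zuc96} D.~Zuckerman. On unapproximable versions of NP-complete problems. \emph{SIAM Journal on Computing}, 25, 1996.

\bibitem{Zuc07} D.~Zuckerman. Linear degree extractors and the inapproximability of max clique and chromatic number. \emph{Theory of Computing}, 3, 2007.

\end{thebibliography}

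\section*{Appendix}

\begin{proof}[Proof of Theorem~\ref{thm:mcc}]
Add $k_0-k\le7$ new vertices to $G$, and join each of them to every other vertex, old or new. The resulting graph $G_0$ has $\omega(G_0)=\omega(G)+k_0-k$. Thus $\omega(G)\ge k$ exactly when $\omega(G_0)\ge k_0$.

For $i\in[k_0]$, let $V_i=V(G_0)\times\{i\}$. Join $(v,i)$ to $(w,j)$ when $i\ne j$ and $\{v,w\}$ is an edge of $G_0$. Each $V_i$ is an independent set, and there are at most $k_0(|V(G)|+7)$ vertices in total.

A clique $\{v_1,\ldots,v_{k_0}\}$ of $G_0$ gives the solution $((v_1,1),\ldots,(v_{k_0},k_0))$. Conversely, the first components of a solution are pairwise adjacent in $G_0$. They are distinct because $G_0$ has no loops, so they form a clique of size $k_0$.
\end{proof}

\end{document}
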